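\documentclass[10pt,reqno]{amsart}
\usepackage[a4paper,centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\Fp}{\mathbb{F}_p}
\nc{\bbA}{\mathbb{A}} \nc{\bbB}{\mathbb{B}} \nc{\bbD}{\mathbb{D}}
\nc{\Aff}{\mathbf{A}}
\nc{\calO}{\mathcal{O}} \nc{\calG}{\mathcal{G}} \nc{\calT}{\mathcal{T}}
\nc{\calU}{\mathcal{U}} \nc{\calN}{\mathcal{N}} \nc{\calH}{\mathcal{H}}
\nc{\calM}{\mathcal{M}} \nc{\calW}{\mathcal{W}} \nc{\calZ}{\mathcal{Z}}
\nc{\Ob}{\overline{\mathcal{O}}}
\nc{\sG}{\mathsf{G}} \nc{\sK}{\mathsf{K}} \nc{\sB}{\mathsf{B}} \nc{\sP}{\mathsf{P}}
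\nc{\sU}{\mathsf{U}} \nc{\sT}{\mathsf{T}} \nc{\sS}{\mathsf{S}} \nc{\sC}{\mathsf{C}}
\nc{\sX}{\mathsf{X}}
\nc{\Res}{\operatorname{Res}} \nc{\Spec}{\operatorname{Spec}}
\nc{\colim}{\operatorname*{colim}}
\nc{\IC}{\mathrm{IC}} \nc{\SL}{\mathrm{SL}} \nc{\loc}{\mathrm{loc}}
\nc{\tube}[1]{\mathopen{]}#1\mathclose{[}}
\nc{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{$\varphi$-rationality of Schubert varieties in Witt flags}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that all Schubert varieties in the Witt affine flag varieties of a reductive group are $\varphi$-rational, provided that the relative root system is reduced. This settles a conjecture of Cass--Louren\c{c}o for every group without a ramified odd unitary factor. There is no restriction on the size of the Schubert variety or on the residue characteristic, and wild ramification is allowed. We turn a minimal counterexample into a compactly supported class on a zastava space, and kill this class by shrinking its support with the help of a single copy of $\SL_2$.
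\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a complete discretely valued field of characteristic $0$, with ring of integers $O$ and algebraically closed residue field $k$ of characteristic $p>0$. A parahoric model of a connected reductive $F$-group $G$ has a Witt affine flag variety \cite{Zhu17,BS17}. Its Schubert varieties $\sS_w$ are perfections of projective $k$-varieties, but their moduli description gives no model of finite type. This is harmless for $\ell$-adic sheaves. For \'etale $\Fp$-sheaves it is a real obstacle, because in equal characteristic their intersection complexes are computed from Frobenius splittings of such models. As in \cite{CL25}, the letter $\varphi$ stands for Frobenius.

In this paper we compute these intersection complexes without using any splitting. We first state the result, then the vanishing theorem behind it, and finally the earlier ideas on which the proof draws.

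\subsection{Affine Schubert varieties}
A perfect variety is $\varphi$-rational if the local cohomology of each local ring is concentrated in top degree and is simple there as a Frobenius module. For a connected perfect variety $Y$, this holds exactly when $\Fp[\dim Y]$ is a simple perverse sheaf \cite[Theorem 1.1]{CL25}, see also \cite{BBL+23}. Cass--Louren\c{c}o conjectured that every $\sS_w$ is $\varphi$-rational \cite[Conjecture 1.3]{CL25}. They proved it when $\sS_w$ is so small that the parahoric acts through its fiber modulo $p$ \cite[Theorems 1.4 and 5.3]{CL25}. The analog in equal characteristic is known by \cite{Cas22,FHLR25,CL25}. We remove the smallness hypothesis.

\begin{theorem}\label{thm:main}
Assume that the relative root system of $G$ is reduced. Then every Schubert variety in every parahoric Witt affine flag variety of $G$ is $\varphi$-rational.
\end{theorem}

The assumption excludes only the groups whose adjoint quotient has a factor $\Res_{E/F}\mathrm{PU}_{2n+1}$ with $n\geq1$. These are the ramified odd unitary groups, and for them we leave the conjecture open. Besides the split groups, the theorem covers the ramified groups of types ${}^2A_{2n-1}$, ${}^2D_n$, ${}^3D_4$, ${}^6D_4$ and ${}^2E_6$, tame or wild, with their products and restrictions of scalars. It yields the mixed characteristic form of the convolution formula in \cite[Theorem 1.2]{Cas22}.

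\begin{corollary}\label{cor:main}
For $G$ as above, the $\Fp$-intersection complex of $\sS_w$ is $\Fp[\dim\sS_w]$, and every finite type deperfection of $\sS_w$ is $\varphi$-nilpotent. At special parahoric level, $\IC_\lambda*\IC_\mu\cong\IC_{\lambda+\mu}$ for all dominant $\lambda$ and $\mu$.
\end{corollary}

\subsection{Zastava spaces}
To a sum $\gamma$ of positive coroots we attach an analytic space $\calZ^\gamma$. Up to a compact torus, it is a mixed characteristic version of the open zastava space. For $G=\SL_2$, its points consist of a primitive Witt vector $a$ of given degree and two functions $x,y$ on the divisor of $a$ with $xy=-1$. Let $2\rho$ be the sum of the positive absolute roots.

\begin{theorem}\label{thm:zastava}
Let $G$ be simply connected with reduced relative root system, and let $\gamma\neq0$. Then $H^i_c(\calZ^\gamma,\Fp)=0$ for all $i\leq\langle2\rho,\gamma\rangle$.
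\end{theorem}

A failure of $\varphi$-rationality in the smallest possible codimension $c$ gives a class in local cohomology. In Section~\ref{sec:minimal} we show that this class survives when the Schubert variety is enlarged by convolution. In the limit it becomes a nonzero element of $H^c_c(\calZ^\gamma,\Fp)$ with $c=\langle2\rho,\gamma\rangle$, see Section~\ref{sec:slices}. So Theorem~\ref{thm:zastava} implies Theorem~\ref{thm:main}.

The vanishing below degree $c$ is of Artin type, and the content of Theorem~\ref{thm:zastava} lies in degree $c$. The divisors occurring in the support of a given class all miss some auxiliary point of characteristic $0$. In Section~\ref{sec:vanishing} we move this condition around under the $\SL_2$ of one simple root. This forces the class into smaller and smaller open subsets, the last of which carries no class. Only a subgroup of rank one has to admit a reductive model, and only over the field of definition of its root. That is why ramified groups are within reach.

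\subsection{Related work}
Enlarging a subvariety by minimal parabolics goes back to Brion's work on multiplicity-free subvarieties \cite{Bri03}, and Larson \cite{Lar26} used it to prove $\varphi$-rationality in finite flag varieties. Lemma~\ref{lem:CM} is a local form of \cite[Lemma 5.10]{CL25}. The spaces in Section~\ref{sec:slices} imitate the zastava spaces of \cite{FM99} and the generalized slices of \cite{BFN19}. The vanishing on semi-infinite orbits in Proposition~\ref{prop:remove} is due to Cass--P\'epin \cite{CP24} and Cass--Xu \cite{CX25}. Lemma~\ref{lem:division} is a variant of the approximation lemmas in \cite{Sch12,KL15}. The shrinking argument is modeled on the use of the Cauchy kernel to locate carriers of analytic functionals, as in \cite{Mar63}.

\section{Minimal counterexamples}\label{sec:minimal}

All schemes are perfect unless stated otherwise. We write $\Aff^n$ for perfect affine space, allowing $n=\infty$, and $W(R)$ for the $O$-Witt vectors of a perfect $k$-algebra $R$. Fix a uniformizer $\pi$ of $O$.

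\subsection{Recollections}
Let $Y$ be an irreducible perfect variety of dimension $d$. By \cite[Theorem 1.1]{CL25}, it is Cohen--Macaulay if and only if $\Fp[d]$ is perverse, and $\varphi$-rational if and only if the natural map $\Fp[d]\to\IC_Y$ is an isomorphism. Up to shift, perfectly smooth pullback is t-exact and commutes with intermediate extension, see \cite[\S2]{Cas22}, especially Theorem 2.16 there. So both properties are open, and local for perfectly smooth covers. If $D\subset Y$ is locally closed of codimension $e>0$, then
\begin{equation}\label{eq:purity}
\calH^i_D(\Fp)=0\quad\text{for}\quad
\begin{cases}i<e&\text{if $Y$ is Cohen--Macaulay near $D$,}\\ i\leq e&\text{if $Y$ is $\varphi$-rational near $D$.}\end{cases}
\end{equation}
In the first case also $H^i_D(Y,\calO)=0$ for $i<e$. A proper map $q$ whose geometric fibers are points or projective lines satisfies $Rq_*\Fp=\Fp$ and $Rq_*\calO=\calO$, as in the proof of \cite[Corollary 4.17]{CL25}.

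\subsection{Loop groups}
Every Schubert variety has a perfectly smooth cover by an Iwahori Schubert variety, and the latter depend only on the simply connected cover of the derived group \cite[\S3]{AGLR22}. So from now on $G$ is simply connected, with reduced relative root system. It is quasi-split by Steinberg's theorem.

Fix a Chevalley--Steinberg pinning, with maximal torus $T$ and opposite unipotent groups $U$ and $U^-$. Let $\calG$ be the associated special parahoric model, with big cell $\calU\times\calT\times\calU^-$ \cite[\S4]{BT84}. The simple coroots identify $\calT$ with $\prod_\beta\Res_{O_\beta/O}\mathbb{G}_m$. Here $\beta$ runs over the simple relative roots, and $O_\beta$ is the ring of integers of the field of definition $F_\beta$ of an absolute root above $\beta$. Let $\lambda\mapsto\pi^\lambda$ be a homomorphic section of $T(F)\to\Lambda:=T(F)/\calT(O)$. We call $\lambda$ dominant if $\pi^\lambda\calU(O)\pi^{-\lambda}\subset\calU(O)$.

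The generalized minors are the morphisms
\[
\Delta_\beta\colon\calG\to\Res_{O_\beta/O}\mathbb{G}_a,\qquad\Delta_\beta(vhv')=h_\beta^{-1}\quad(v\in\calU,\ h\in\calT,\ v'\in\calU^-).
\]
They are matrix coefficients on the generic fiber. They extend to the normal scheme $\calG$ because the big cell is dense in the special fiber. In $G$, the big cell is the locus where all $\Delta_\beta$ are invertible.

Let $\sG$ be the loop group of $G$, and let $\sK,\sU,\sT,\sU^-$ be the positive loop groups of $\calG,\calU,\calT,\calU^-$. Let $\sB\supset\sU$ and $\sB^-\supset\sU^-$ be the two opposite Iwahori subgroups of $\sK$. They are conjugate under the longest element $w_0$ of the finite Weyl group $W_0$. For $w$ in the affine Weyl group, $\sC_w\subset\sS_w\subset\sG/\sB$ are the Schubert cell and its closure, and $\sG_w\subset\sG$ is the preimage of $\sS_w$. For dominant $\lambda$, the open $\sB\times\sB^-$-orbit in $\sK\pi^\lambda\sK$ is
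\[
\Omega_\lambda=\sB\pi^\lambda\sB^-=\sU\pi^\lambda\sT\sU^-,\qquad\dim\Omega_\lambda/\sB^-=\langle2\rho,\lambda\rangle+\ell(w_0).
\]
Its closure is an affine scheme $\sG_{\leq\lambda}$. For dominant $\nu$ we put
\begin{equation}\label{eq:X}
\sX_\nu=\sB\pi^\nu\sB\times^{\sB}\sG_{\leq\lambda}\times^{\sB^-}\sB^-\pi^\nu\sB^-
=\sU\pi^\nu\times^{\sU}\sG_{\leq\lambda}\times^{\sU^-}\pi^\nu\sU^-,
\end{equation}
where the equality comes from the Iwahori decomposition. This is the product of $\sG_{\leq\lambda}$ and an affine space, and multiplication defines $q\colon\sX_\nu\to\sG_{\leq\lambda+2\nu}$.

\subsection{Raising bad pairs}
The $\varphi$-rational locus of $\sS_w$ is an open union of cells. Call $(u,w)$ \emph{bad} if $u\leq w$ and $\sC_u$ lies outside this locus. For the rest of this section, assume that bad pairs exist, and let $c>0$ be the least codimension $\ell(w)-\ell(u)$ of a bad pair.

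\begin{lemma}\label{lem:CM}
If $u\leq w$ has codimension $c$, then $\sS_w$ is Cohen--Macaulay near $\sC_u$.
\end{lemma}

\begin{proof}
We induct on $\ell(w)$. Write $w=sv>v$ with $s$ simple, and consider the birational map $q\colon Y=\sP_s\times^{\sB}\sS_v\to\sS_w$, where $\sP_s=\sG_s$. Locally, $Y$ is $\Aff^1\times\sS_v$. The preimage of $\sC_u$ is the union of its intersections $D_{u'}$ with $\sP_s\times^{\sB}\sC_{u'}$ for $u'\in\{u,su\}$. These have codimension at least $\max(c-1,1)$ in $Y$.

If $\ell(v)-\ell(u')<c$, then $Y$ is $\varphi$-rational near $D_{u'}$. Otherwise $\ell(v)-\ell(u')=c$, so $D_{u'}$ has codimension at least $c$, and $Y$ is Cohen--Macaulay near it by induction. By \eqref{eq:purity} and $Rq_*\Fp=\Fp$, we get $\calH^i_{\sC_u}(\Fp)=0$ for $i<c$.

Near $\sC_u$, the negative perverse cohomology sheaves of $\Fp[\ell(w)]$ are supported on $\sC_u$. By the vanishing just proved, they are zero at its generic point. Their supports are $\sB(k)$-stable, so they vanish near $\sC_u$.
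\end{proof}

\begin{lemma}\label{lem:class}
A pair $u\leq w$ of codimension $c$ is bad if and only if $H^c_{\sB u\sB}(\sG_w,\Fp)\neq0$.
\end{lemma}

\begin{proof}
Near $\sC_u$, the map $\Fp[\ell(w)]\to\IC$ is a surjection of perverse sheaves, and its kernel $\mathcal{K}$ is supported on $\sC_u$. The formation of $\mathcal{K}$ commutes with perfectly smooth pullback, so $\mathcal{K}$ is $\sB$-equivariant. The orbit map $\sB\to\sC_u$ has a section, so $\mathcal{K}\cong\Fp^{\,r}[\ell(u)]$, with $r>0$ exactly when the pair is bad. Therefore $\calH^c_{\sC_u}(\Fp)=\Fp^{\,r}$. The same holds after perfectly smooth pullback, and we pass to the limit $\sG_w$.
\end{proof}

This criterion is preserved by inversion in $\sG$. Hence the next lemma also has a mirror image, with $s$ on the right.

\begin{lemma}\label{lem:raise}
Let $(u,w)$ be bad of codimension $c$, and let $s$ be simple with $su>u$. Then $sw>w$. Put $Y=\sP_s\times^{\sB}\sG_w$ and $D=\sB s\sB\times^{\sB}\sB u\sB$, and let $q\colon Y\to\sG_{sw}$ be multiplication. The map
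\[
H^c_D(Y,\Fp)\to H^c_{q^{-1}(\sB su\sB)}(Y,\Fp)=H^c_{\sB su\sB}(\sG_{sw},\Fp)
\]
is injective, also after taking the product with an affine space. In particular, $(su,sw)$ is bad.
\end{lemma}

\begin{proof}
If $sw<w$, then $\sS_w$ is $\sP_s$-stable. So $(su,w)$ is bad, against the choice of $c$.

As $D$ maps isomorphically onto $\sB su\sB$, it is closed in $q^{-1}(\sB su\sB)$. Its complement $D'$ there is empty unless $su\leq w$. In that case $su\neq w$, and $D'$ is open in $\sP_s\times^{\sB}\sB su\sB$, of codimension $c-1>0$ in $Y$. The pair $(su,w)$ is not bad. So \eqref{eq:purity}, applied to the finite-dimensional quotients of $Y$, gives $H^{c-1}_{D'}(Y,\Fp)=0$. This proves injectivity. Near $D$, the scheme $Y$ is $\Aff^1\times\sG_w$, so the last claim follows from Lemma~\ref{lem:class}.
\end{proof}

\begin{proposition}\label{prop:minimal}
There are dominant $\mu<\lambda$ with $c=\langle2\rho,\lambda-\mu\rangle$ such that the following holds for every dominant $\nu$. The map $q$ extends to a projective map $\bar q\colon\overline{\sX}_\nu\to\sG_{\leq\lambda+2\nu}$, with $\sX_\nu$ open in $\overline{\sX}_\nu$. Let $D_\nu\subset\sX_\nu$ be the locus where the middle factor lies in $\Omega_\mu$, and let $E_\nu=\bar q^{-1}(\Omega_{\mu+2\nu})$. Then $D_\nu$ is closed in $E_\nu$, the cohomology of $\calO$ with supports in either set vanishes below degree $c$, and
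\[
0\neq H^c_{D_\nu}(\overline{\sX}_\nu,\Fp)\hookrightarrow H^c_{E_\nu}(\overline{\sX}_\nu,\Fp).
\]
\end{proposition}

\begin{proof}
Take a bad pair $(u,w)$ of codimension $c$. The positive affine roots $\theta$ with $u^{-1}\theta<0$ all decrease along a segment from the base alcove to its $u$-translate. So some $y_0\in W_0$ makes all their gradients positive. Let $y=\tau y_0$, where the translation $\tau$ adds a large constant to every affine root of positive gradient. Then $y\theta>0$ for all these $\theta$, so $\ell(yu)=\ell(y)+\ell(u)$. Also $sy<y$ for every simple $s\in W_0$.

By Lemma~\ref{lem:raise}, the pair $(yu,yw)$ is bad and $\ell(yw)=\ell(y)+\ell(w)$. So both entries are longest in their left $W_0$-cosets. After doing the same on the right, we may assume that $u$ and $w$ are longest in their double cosets. Then $\sG_w=\sG_{\leq\lambda}$ and $\sB u\sB=\Omega_\mu w_0$ for some dominant $\mu<\lambda$.

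Define $\overline{\sX}_\nu$ by replacing the two outer factors of \eqref{eq:X} with contracted products of minimal parahorics along reduced words. The dimension formula for $\Omega_\mu$ shows that lengths add, so $D_\nu$ maps isomorphically onto $\Omega_{\mu+2\nu}$. Now multiply the minimal parahorics into the middle factor one at a time. On the open set where the remaining ones lie in their open cells, each step is the map of Lemma~\ref{lem:raise}, or its mirror image, times an affine space. This gives the injectivity. The nonvanishing is Lemma~\ref{lem:class}. The claim about $\calO$ follows from Lemma~\ref{lem:CM}, flat base change and $R\bar q_*\calO=\calO$.
\end{proof}

\section{Tubes and compact supports}\label{sec:tubes}

This section sets up the analytic tools. Let $C$ be a completed algebraic closure of a Laurent series field over $k$, with valuation ring $O_C$ and maximal ideal $\mathfrak m$. The letter $\varpi$ denotes a nonzero element of $\mathfrak m$, which may vary.

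\subsection{Arc sheaves}
We use sheaves on the arc site of perfectoid $C$-algebras $R$, whose covers are the finite families that are jointly surjective on Berkovich spectra $\calM(R)$. We need two facts from \cite[\S\S3--4]{Sch24}. First, $R$, $R^\circ$ and $R^{\circ\circ}$ define sheaves, and $R$ and $R^{\circ\circ}$ have no higher cohomology. Second, a finitary complex of sheaves, meaning one that commutes with filtered colimits of strictly totally disconnected algebras, vanishes if it vanishes on algebraically closed fields. By the first fact, $\Ob(R)=R/R^{\circ\circ}$ is an acyclic finitary sheaf, and there is an exact sequence
\begin{equation}\label{eq:AS}
0\to\Fp\to\Ob\xrightarrow{\varphi-1}\Ob\to0.
\end{equation}
All functors and quotients below are sheafified.

Call a sheaf $V$ \emph{locally compact} if it is quasi-separated and is the filtered union of its relatively compact opens $j\colon V'\to V$, that is, of the opens contained in a quasi-compact subsheaf. This property passes to locally closed subsheaves, and in both directions along torsors under quasi-compact groups. Put
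\[
R\Gamma_c(V,\mathcal{F})=\colim_{V'}R\Gamma(V,j_!j^*\mathcal{F}),\qquad H^i_c(V)=H^i_c(V,\Fp).
\]
As in topology, $R\Gamma_c$ is covariant for open immersions, commutes with increasing unions, and has excision triangles. It is contravariant for quasi-compact maps and satisfies descent along quasi-compact surjections. A class is \emph{carried} by an open $V'\subset V$ if it comes from $H^i_c(V')$.

For a map $f\colon V\to V_0$ of locally compact sheaves, $R\Gamma_c(V,\Fp)$ is the compactly supported cohomology of $V_0$ with coefficients in $\colim_{V'}Rf_*j_!\Fp$. This complex is finitary, because each term is computed by an affinoid hypercover of a quasi-compact sheaf. Its value at a geometric point is $R\Gamma_c$ of the fiber. Hence
\begin{equation}\label{eq:fiberwise}
R\Gamma_c(V,\Fp)=0\quad\text{if $R\Gamma_c(-,\Fp)$ vanishes on all geometric fibers of $f$.}
\end{equation}

Let $\Gamma$ be a quasi-compact separated flat perfect $O_C$-scheme. Its generic fiber $\Gamma_C$ is the quasi-compact sheaf $R\mapsto\Gamma(R^\circ)$. Let $Z$ be a closed subset of the special fiber with quasi-compact complement. Its \emph{tube} is the open subsheaf $\tube{Z}=\Gamma_C\setminus(\Gamma\setminus Z)_C$. For locally closed $Z$ we first shrink $\Gamma$, and for $k$-schemes we first extend scalars to $O_C$. We have
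\begin{equation}\label{eq:tube}
R\Gamma_c(\tube{Z},\Ob)=R\Gamma_Z(\Gamma,\calO\otimes_{O_C}C/\mathfrak m),
\end{equation}
compatibly with enlarging $Z$. Indeed, if $\Gamma=\Spec A$, then $\Gamma_C$ is represented by $R=\widehat A[1/\varpi]$, and $R/R^{\circ\circ}=A\otimes C/\mathfrak m$. The formula follows by Mayer--Vietoris and excision. Applying it to proper varieties, and using \eqref{eq:AS} and excision, we also see that a perfect $k$-variety has the same $R\Gamma_c(-,\Fp)$ as its analytification over any algebraically closed extension of $C$.

\subsection{Depth}
Fix an integer $c\geq0$. A locally compact sheaf $V$ has \emph{depth $\geq c$} if $H^i_c(V,\Ob)=0$ for $i<c$. Then \eqref{eq:AS} gives $H^i_c(V)=0$ for $i<c$ and $H^c_c(V)=H^c_c(V,\Ob)^{\varphi=1}$.

\begin{lemma}\label{lem:depth}
Let $V$ have depth $\geq c$, and let $H$ be a connected affine perfect $k$-group.
\begin{enumerate}
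\item The product $V\times H_C$ has depth $\geq c$, and $H^c_c(V)\cong H^c_c(V\times H_C)$. Any action of $H_C$ on $V$ is trivial on $H^c_c(V)$.
\item If $H_C$ acts freely on $V$, then $V/H_C$ has depth $\geq c$, and $H^c_c(V/H_C)\cong H^c_c(V)$.
\item If $Z\subset Y$ are $k$-schemes as above with $H^i_Z(Y,\calO)=0$ for $i<c$, then $\tube{Z}$ has depth $\geq c$, and $H^c_c(\tube{Z})=H^c_Z(Y,\Fp)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $k$-vector spaces $M,N$ with bijective Frobenius, we have
\[
(M\otimes_kN)^{\varphi=1}=M^{\varphi=1}\otimes_{\Fp}N^{\varphi=1}.
\]
Indeed, the smallest $M'\subset M$ such that $M'\otimes N$ contains a given fixed vector is finite-dimensional and $\varphi$-stable, so it has a basis of fixed vectors.

Taking $N=C/\mathfrak m$ in \eqref{eq:tube} gives (3). Next, $R\Gamma_c(V\times H_C,\Ob)=R\Gamma_c(V,\Ob)\otimes_k\calO(H)$, and $N=\calO(H)$ gives the isomorphism in (1). Its inverse is restriction to the identity of $H$. So the pullbacks along an action and along the projection agree. Part (2) follows from this and the descent spectral sequence.
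\end{proof}

\begin{lemma}\label{lem:move}
Let $V$ have depth $\geq c$, and let $f\in\calO(V)$. If $\eta\in H^c_c(V)$ is carried by $\{|f|<1\}$ and also by $\{|1-f|<1\}$, then $\eta=0$.
\end{lemma}

\begin{proof}
For $g\in\calO(V)$, let $g\eta\in H^c_c(V,\Ob)$ be the image of $\eta$ under the map $\Fp\to\Ob$ sending $1$ to $g$. It is additive in $g$, and it vanishes if $|g|<1$ on a carrier. So $1\cdot\eta=f\eta+(1-f)\eta=0$. But $H^c_c(V)$ injects into $H^c_c(V,\Ob)$.
\end{proof}

\begin{definition}
Let $k[\![\varpi]\!]\subset O_C$ be such that the algebraic closure of $k(\!(\varpi)\!)$ is dense in $C$. Let $\Gamma_1$ be the perfection of a flat affine $k[\![\varpi]\!]$-scheme of finite type. Assume that $\Gamma_1[1/\varpi]$ is perfectly smooth and geometrically irreducible of dimension $d$. Let $Z_1$ be a closed subset of the special fiber with $\dim Z_1\leq d-c$. The tube of $Z_1\times\Aff^\infty$ in $\Gamma_1\times\Aff^\infty$ is called a \emph{chart}, and $\calM(R)=(\Gamma_1\times\Aff^\infty)_C$ is its \emph{ambient affinoid}.
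\end{definition}

\begin{lemma}\label{lem:chart}
A chart $Y\subset\calM(R)$ has depth $\geq c$. For $f\in R$, the opens $Y\cap\{|f|<1\}$ and $Y\cap\{|f|>1\}$ are charts or empty, with ambient affinoids $\{|f|\leq1\}$ and $\{|f|\geq1\}$.
\end{lemma}

\begin{proof}
Write $\Gamma_1=\Spec A$ and $I=(\varpi^{1/p^\infty})\subset A$. By \eqref{eq:tube} and flat base change, we must show that $H^i_{Z_1}(A[1/\varpi]/I)=H^{i+1}_{Z_1}(I)$ vanishes for $i<c$. As $Z_1$ has codimension at least $c+1$, it suffices to show that $H^i_{\mathfrak p}(I_{\mathfrak p})=0$ for all primes $\mathfrak p$ and $i<\dim A_{\mathfrak p}$.

Choose a noetherian deperfection $A_0$. The cohomology modules of its dualizing complex, other than the canonical module, become nilpotent Cartier modules after inverting $\varpi$ \cite[Lemma 2.10]{CL25}. By local duality, a fixed power $\varpi^N$ therefore kills the image of $H^i_{\mathfrak p}(A_{0,\mathfrak p})$ in $H^i_{\mathfrak p}(A_{\mathfrak p})$. Applying powers of $\varphi^{-1}$, we find that $I$ kills $H^i_{\mathfrak p}(A_{\mathfrak p})$. Now $I$ is a colimit of copies of $A$ along multiplications by elements of $I$, and the vanishing follows.

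For the second claim we may change $f$ by an element of $R^{\circ\circ}$. After enlarging $k[\![\varpi]\!]$ and moving finitely many variables into $A$, we then have $f\in A[1/\varpi]$. Replace $A$ by the perfection of $A[f]$, respectively $A[1/f]$. Replace $Z_1$ by the part of its preimage where the new generator vanishes, which injects into $Z_1$.
\end{proof}

\subsection{Primitive elements}
For perfectoid $R$, put $\bbA=W(R^\circ)$ and $\bbB=\bbA[1/[\varpi]]$. Thus $\bbB/\pi^n=W(R)/\pi^n$. We write $z=\sum_j[z_j]\pi^j$ for Teichm\"uller expansions, and $z\mapsto\bar z$ for the reduction $\bbA\to W(\bar R)$, where $\bar R=R^\circ/R^{\circ\circ}$.

An element $a\in\bbA$ is \emph{primitive of degree $m$} if $\bar a\in\pi^mW(\bar R)^\times$, as in \cite{FF18}. Up to a unit, it then has the form $\pi^m-[\varpi]b$ with $b\in\bbA$. So $[\varpi],a$ is a regular sequence, and $a$ is a nonzerodivisor. Let $\bbA_\loc\subset\bbB_\loc$ be obtained from $\bbA\subset\bbB$ by inverting all primitive elements, among them $\pi$. Regularity gives
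\begin{equation}\label{eq:intersection}
\bbA_\loc\cap\bbB=\bbA,\qquad\bbA_\loc\cap\bbB[1/\pi]=\bbA[1/\pi].
\end{equation}
Reduction extends to $\bbA_\loc\to W(\bar R)[1/\pi]$. An element whose reduction lies in $\pi^{\mathbb{Z}}W(\bar R)^\times$ is a unit of $\bbA_\loc$. For a finite extension of $F$, the analogous rings arise by extension of scalars, since a primitive element divides its norm.

For $a$ primitive, call $z\in\bbB$ \emph{small modulo $a$} if $z\in W(R^{\circ\circ})+a\bbB$. The small elements form an $\bbA$-module. Any $z$ becomes small after multiplication by a high power of the ideal $(\pi,[\varpi])$. If $a$ has degree one, then $\bbB/a$ is an untilt of $R$ with power-bounded subring $\bbA/a$, and we write $|z|_a$ for the absolute value of $z$ in it at a point.

\begin{lemma}\label{lem:division}
Let $a$ be primitive of degree $m$, and let $z\in\bbB$. There is $z'\in z+a\bbB$ with the following properties. The locus in $\calM(R)$ where $z$ is small modulo $a$ is $\{|z'_j|<1\text{ for }j<m\}$. Over this locus, all Teichm\"uller coefficients of $z'$ are topologically nilpotent. If $m=1$, then $\max(|z|_a,1)=\max(|z_0'|,1)$ everywhere.
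\end{lemma}

\begin{proof}
For $m=0$ take $z'=0$. Otherwise assume $a=\pi^m-[\varpi]b$. Write $z=z_<+\pi^mz_\geq$ with $z_<=\sum_{j<m}[z_j]\pi^j$, and put $\Theta z=z_<+[\varpi]bz_\geq$. It is congruent to $z$ modulo $a$.

At a point, $\|z\|=\sup_j|z_j|$ and $\|z\|_<=\max_{j<m}|z_j|$ are ultrametric seminorms. Call $z$ reduced if they agree. If $\|z\|_<>|\varpi|\,\|z\|$, then $\Theta z$ is reduced. Otherwise $\|\Theta z\|\leq|\varpi|\,\|z\|$. In particular $\Theta$ preserves reduced elements. So for large $n$, at every point the element $z'=\Theta^nz$ is reduced or has norm less than $1$.

A reduced element of norm at least $1$ is not small. To see this, scale it to norm $1$. If it were small, then \eqref{eq:intersection} would put it in $W(R^{\circ\circ})+a\bbA$, where $\|\cdot\|_<$ is less than $1$. This proves the first two properties. For $m=1$, a reduced element is $[z_0']$ times a unit of $\bbA$.
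\end{proof}

Let a subscript $1$ denote the kernel of reduction. We call $v\in U(\bbB_\loc)$ \emph{small} if locally $v\in\calU(\bbB)\,U(\bbA_\loc)_1$. We call $v'\in U^-(\bbB_\loc)$ small if locally $v'\in U^-(\bbA_\loc)_1\,\calU^-(\bbB)$.

\begin{lemma}\label{lem:small}
Smallness is an open condition. For any $v$ and $v'$, the elements $\pi^\nu v\pi^{-\nu}$ and $\pi^{-\nu}v'\pi^\nu$ are small when $\nu$ is sufficiently dominant.
\end{lemma}

\begin{proof}
Filter $\calU$ by the normal subgroups $\calU_j$ generated by the roots of height at least $j$. The successive quotients are vector groups. For the additive group, $z/a$ is small if and only if $z$ is small modulo $a$, by \eqref{eq:intersection}. So both claims hold for these quotients.

We treat $v\in U_j(\bbB_\loc)$ by descending induction on $j$. Over the open locus where $v$ is small modulo $U_{j+1}$, we can write $v=v_1v_2v_3$ with $v_1\in\calU_j(\bbB)$, $v_2\in U_{j+1}(\bbB_\loc)$ and $v_3\in U_j(\bbA_\loc)_1$. Then $v$ is small if and only if $v_2$ is. Moreover, $v_2$ is small in $U_j$ if and only if it is small in $U_{j+1}$. Indeed, by \eqref{eq:intersection} the two factors of a decomposition of $v_2$ have images in $(\calU_j/\calU_{j+1})(\bbA)_1$, and these lift to $\calU_j(\bbA)_1$. This proves openness. The second claim follows by the same induction, because conjugation by $\pi^\nu$ preserves $\calU_j(\bbB)$ and $U_j(\bbA_\loc)_1$.
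\end{proof}

\section{From Schubert varieties to zastava spaces}\label{sec:slices}

We now assemble the tubes of the orbits $\Omega_{\mu+2\nu}$ into a single analytic space.

\subsection{Analytic slices}
Let $\lambda$ be dominant and $\mu\in\Lambda$. Let $\widehat{\calW}{}^\lambda_\mu(R)$ be the set of $g\in G(\bbB[1/\pi])\cap\sG_{\leq\lambda}(R)$ that can be written as
\[
g=vhv',\qquad v\in U(\bbB_\loc),\quad h\in T(\bbA_\loc),\quad v'\in U^-(\bbB_\loc),\quad\bar h\in\pi^\mu\sT(\bar R).
\]
This decomposition is unique, so the following quotient is by a free action:
\[
\calW=\calW^\lambda_\mu=\calU(\bbB)\backslash\widehat{\calW}{}^\lambda_\mu/\calU^-(\bbB).
\]
We put $\calZ^\gamma=\calW^0_{-\gamma}$ and $\widehat{\calZ}{}^\gamma=\widehat{\calW}{}^0_{-\gamma}$. Let $m_\beta$ be the normalized valuation of the $\beta$-coordinate of $\pi^\gamma$. By \eqref{eq:intersection},
\[
\widehat{\calZ}{}^\gamma(R)=\{g\in\calG(\bbB):\Delta_\beta(g)\text{ is primitive of degree $m_\beta$ for all }\beta\}.
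\]

For dominant $\nu$, let $\calW(\nu)\subset\calW$ be the locus where $\pi^\nu v\pi^{-\nu}$ and $\pi^{-\nu}v'\pi^\nu$ are small. By Lemma~\ref{lem:small}, these are increasing opens which exhaust $\calW$. If $\mu+2\nu$ is dominant, let $\widetilde{\calW}(\nu)$ be the sheaf of points of $\sX_\nu(R)$ whose image under $q$ lies in $\sG_{\leq\lambda+2\nu}(R^\circ)$ and reduces into $\Omega_{\mu+2\nu}$. It is locally closed in the product of a tube and an analytic affine space, so it is locally compact.

\begin{lemma}\label{lem:torsor}
The sheaf $\widetilde{\calW}(\nu)$ is a torsor over $\calW(\nu)$ under $(\sU\times\sU^-)_C=\calU(\bbA)\times\calU^-(\bbA)$. In particular, $\calW$ is locally compact.
\end{lemma}

\begin{proof}
A point of $\sX_\nu(R)$ has a representative $(u\pi^\nu,g,\pi^\nu u')$ with $u\in\calU(\bbB)$ and $u'\in\calU^-(\bbB)$, because $\bbB$ surjects onto each $W(R)/\pi^n$. This representative is unique up to $\calU(\bbB)\times\calU^-(\bbB)$. Put $g'=u\pi^\nu g\pi^\nu u'$.

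Suppose that $g'\in G(\bbA[1/\pi])$ reduces into $\Omega_{\mu+2\nu}$. Then its minors are units after localization, so
\[
g'\in\calU(\bbA)\,U(\bbA_\loc)_1\cdot T(\bbA_\loc)\cdot U^-(\bbA_\loc)_1\,\calU^-(\bbA).
\]
Hence $g$ defines a point of $\calW(\nu)$.

Conversely, let $g$ represent a point of $\calW(\nu)$. Locally, we can choose $u$ and $u'$ so that the unipotent parts of $g'$ lie in $U^{\pm}(\bbA_\loc)_1$. Then $g'\in G(\bbA[1/\pi])$ by \eqref{eq:intersection}, and $g'$ reduces into $\Omega_{\mu+2\nu}$. By \eqref{eq:intersection} again, the admissible pairs $(u,u')$ form one orbit under $\calU(\bbA)\times\calU^-(\bbA)$.
\end{proof}

\begin{proposition}\label{prop:nonzero}
If bad pairs exist, and $c,\lambda,\mu$ are as in Proposition~\ref{prop:minimal}, then $H^c_c(\calW^\lambda_\mu)\neq0$.
\end{proposition}

\begin{proof}
As $\bar q$ is projective, the tube $\tube{E_\nu}$ consists of the points of $\overline{\sX}_\nu(R)$ lying over $\tube{\Omega_{\mu+2\nu}}$. So we have open immersions
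\[
\tube{D_\nu}\subset\widetilde{\calW}(\nu)\subset\tube{E_\nu}.
\]
By Lemma~\ref{lem:torsor}, the first term is the preimage of $\calW(0)$. Proposition~\ref{prop:minimal} and Lemma~\ref{lem:depth} show that $H^c_c(\calW(0))=H^c_c(\tube{D_\nu})$ is nonzero and injects into $H^c_c(\tube{E_\nu})$. This injection factors through $H^c_c(\calW(\nu))$. Now pass to the colimit over $\nu$.
\end{proof}

\subsection{Removing the modification}
The cohomology of $\calW^\lambda_\mu$ depends only on $\lambda-\mu$.

\begin{proposition}\label{prop:remove}
We have $R\Gamma_c(\calW^\lambda_\mu,\Fp)\cong R\Gamma_c(\calZ^{\lambda-\mu},\Fp)$.
\end{proposition}

\begin{proof}
Let $\Sigma_\kappa\subset\sG/\sK$ be the orbit of $\pi^\kappa$ under the loop group of $U$. These semi-infinite orbits are the attractors for a regular dominant cocharacter of the split part of $T$, and they stratify each Schubert variety \cite[\S5]{AGLR22}. Stratify $\calW^\lambda_\mu$ by the conditions $g\sK\in\Sigma_\kappa$.

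On such a stratum, we can locally write $g=u\pi^\kappa g_0$ with $u\in U(\bbB[1/\pi])$, since $\bbB[1/\pi]$ is $\pi$-adically dense in $W(R)[1/\pi]$. Here $g_0\in G(\bbB[1/\pi])\cap\sK(R)=\calG(\bbB)$ is unique up to $\calU(\bbB)$. So $g\mapsto g_0$ maps the stratum to $\calZ^{\kappa-\mu}$. Put $Y=\sG_{\leq\lambda}^{-1}/\sK$. The rule $u\mapsto\pi^{-\kappa}u^{-1}\sK$ identifies each fiber with the analytification of $\Sigma_{-\kappa}\cap Y$. For $\kappa=\lambda$ this is a point, and the stratum is isomorphic to $\calZ^{\lambda-\mu}$. By \eqref{eq:fiberwise} and excision, it remains to see that
\[
R\Gamma_c(\Sigma_{-\kappa}\cap Y,\Fp)=0\quad\text{for }\kappa\neq\lambda.
\]

This is known from \cite{CP24,CX25}, and we recall a proof. We may compute on a Demazure resolution of $Y$. It is an equivariant tower of projective line bundles, with nonzero weight on each fiber over a fixed point. So its attracting cells are affine spaces, and exactly one of them is a point. The other cells have $R\Gamma_c(-,\Fp)=0$. Thus exactly one $\kappa$ contributes, and it must be $\lambda$.
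\end{proof}

\subsection{Charts}
Let $\gamma$ be a sum of positive coroots, and put $c=\langle2\rho,\gamma\rangle$.

\begin{proposition}\label{prop:charts}
There is a family of charts $Y\subset\calM(R)$, each equipped with an element of $\widehat{\calZ}{}^\gamma(R)$, with the following property. A locally compact sheaf $V$ over $\calZ^\gamma$ has depth $\geq c$ if all the $V\times_{\calZ^\gamma}Y$ do. In particular, $\calZ^\gamma$ has depth $\geq c$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:depth} and~\ref{lem:torsor}, it suffices to exhaust $\widetilde{\calW}(\nu)$ by charts, for $\lambda=0$ and $\nu$ sufficiently dominant. The orbit $\Omega=\Omega_{2\nu-\gamma}$ has codimension $c$ in $\sG_{\leq2\nu}$. It is closed in the principal open subset where the appropriate Teichm\"uller coefficient of each minor is invertible. Indeed, it is cut out there by the vanishing of the lower coefficients and the integrality of the unipotent parts.

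Restrict $q\colon\sX_\nu\to\sG_{\leq2\nu}$ to this open subset, and divide on the right by a deep congruence subgroup. We get a birational map $\Spec A_2\to\Spec A_1$ of affine perfect varieties with perfectly smooth source. The original map is its product with $\Aff^\infty$. Let $f_1,\dots,f_r\in A_1$ cut out the image of $\Omega$, and let $y_1,\dots,y_s$ generate $A_2$ as a perfect algebra. For $N\geq1$, take $\Gamma_1$ to be the perfection of the spectrum of
\[
(A_1\otimes_kk[\![\varpi]\!])[f_i^N/\varpi,\ \varpi^Ny_j]\subset A_2\otimes_kk(\!(\varpi)\!).
\]
Let $Z_1$ be the common zero locus of $\varpi$ and the new generators. It injects into the image of $\Omega$, so we get a chart. These charts exhaust $\widetilde{\calW}(\nu)$ as $N$ grows. Their ambient affinoids also lie in $\widetilde{\calW}(\nu)$, so the proof of Lemma~\ref{lem:torsor} provides the elements of $\widehat{\calZ}{}^\gamma(R)$.
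\end{proof}

\section{Vanishing on zastava spaces}\label{sec:vanishing}

In this section we prove Theorem~\ref{thm:zastava}. Fix $\gamma\neq0$, and write $\calZ=\calZ^\gamma$ and $c=\langle2\rho,\gamma\rangle$. Since $c>0$, some simple root $\alpha$ pairs positively with $\gamma$. Put $F'=F_\alpha$ and $m=m_\alpha$, and let $O',\pi',\bbA',\bbB'$ be attached to $F'$. View $\alpha$ as a homomorphism $T\to\Res_{F'/F}\mathbb{G}_m$, and let $n>0$ be the normalized valuation of $\alpha(\pi^\gamma)$.

\subsection{Coordinates in rank one}
The root system is reduced, so $\calG$ contains the subgroup $\calH=\Res_{O'/O}\SL_2$ attached to $\alpha$. We identify $\calU_\alpha$ with the \emph{lower} unipotent matrices. We have $\calU=\calN\rtimes\calU_\alpha$ and $\calU^-=\calN^-\rtimes\calU_{-\alpha}$, where $\calN$ and $\calN^-$ are normalized by $\calH$. Roman letters denote generic fibers.

Take the representation of $G_{F'}$ whose lowest weight is minus the fundamental weight of $\alpha$. Its block on the two lowest weight spaces is a morphism
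\[
A=\begin{pmatrix}a&x\\y&d\end{pmatrix}\colon\calG\to\Res_{O'/O}\mathrm{M}_2,
\]
which is integral for the same reason as the minors. It is left $\calN$-invariant, right $\calN^-$-invariant and $\calH$-equivariant on both sides. For $h\in T$ we have $A(h)=\operatorname{diag}(h_\alpha^{-1},h_\alpha^{-1}\alpha(h))$. So on $\widehat{\calZ}$, the elements $a=\Delta_\alpha$ and $\det A$ are primitive in $\bbA'$, of degrees $m$ and $2m-n$. In particular $m\geq1$. The element $a$ and the classes of $x$ and $y$ in $\bbB'/a$ are well defined on $\calZ$.

The minors $\Delta_\beta$ with $\beta\neq\alpha$ are $\calH$-invariant on both sides. Let $\delta$ be the product of their norms to $O$. In $G$, the locus $\delta\neq0$ is $N\cdot TH\cdot N^-$, and $\det A$ is invertible on it.

We now pick $0\neq t\in\mathfrak m$, to be specified later, and put $\xi=\pi'-[t]\in\bbA'$. Let $\calZ'\subset\calZ$ be the open locus where $\delta$ is invertible in $\bbB'/\xi$. Let $\calZ^\circ\subset\calZ'$ be the locus where $a$ is invertible there too. For $i,j\geq0$, define the open subsheaf
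\[
V(i,j)=\{g\in\calZ':\xi^iy\text{ and }\xi^jx\text{ are small modulo }a\}.
\]
On $\calZ^\circ$, the element $\xi$ is invertible modulo $a$. So the same conditions define $V^\circ(i,j)\subset\calZ^\circ$ for all integers $i,j$. These opens grow with $i$ and $j$.

\begin{lemma}\label{lem:shift}
There is an automorphism of $\calZ^\circ$ that maps $V^\circ(i,j)$ onto $V^\circ(i+1,j-1)$ for all $i,j$.
\end{lemma}

\begin{proof}
Let $\zeta\in\bbA$ be the norm of $\xi$. Then $\bbB/\zeta=\bbB'/\xi$, and $\pi$ is invertible in this ring. Let $\tau$ be the point of the adjoint torus on which $\alpha$ takes the value $\xi^{-1}$ and the other simple roots take the value $1$. It acts by conjugation on $\calG$ over $\bbB[1/\zeta]$. It fixes the minors and sends $(x,y)$ to $(\xi x,\xi^{-1}y)$.

Let $g$ represent a point of $\calZ^\circ$. Over the $\zeta$-adic completion of $\bbB$, it lies in $N\cdot TH\cdot N^-$. For any $r$, we can change the representative so that its components in $N$ and $N^-$ are trivial modulo $\zeta^r$, and $x\equiv y\equiv0$ modulo $\xi^r$. For large $r$, the conjugate $\tau g\tau^{-1}$ then has no pole along $\zeta$, so it lies in $\calG(\bbB)$.

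Two such representatives differ by elements of $\calU^\pm(\bbB)$ whose components in $\calN^\pm$ are trivial modulo $\zeta^r$ and whose components in $\calU_{\pm\alpha}$ are trivial modulo $\xi^r$. Their conjugates again lie in $\calU^\pm(\bbB)$. So conjugation by $\tau$ is well defined on $\calZ^\circ$, and $\tau^{-1}$ gives its inverse.
\end{proof}

To let $\calH$ act, we choose integral representatives of $x$ and $\xi^iy$. Let $J\subset\bbA'$ be the ideal of elements whose reduction is divisible by $\pi'^m$. An element is small modulo $a$ exactly when it lies in $J+a\bbB'$, and $J\cap a\bbB'=a\bbA'$. For $i\geq0$, let $\widetilde V_i$ be the sheaf of pairs $(g,A')$. Here $g\in\calU(\bbB)\backslash\widehat{\calZ}/\calN^-(\bbB)$ lies over $\calZ'$, and
\[
A'=\begin{pmatrix}a&x\\y'&d'\end{pmatrix}\in\begin{pmatrix}1&0\\\bbB'&\xi^i\end{pmatrix}A(g),\qquad x,y'\in J.
\]
Then $\widetilde V_i\to V(i,0)$ is a torsor under $\bbA'\times\bbA'$. From $ad'=\xi^i\det A+xy'$ and \eqref{eq:intersection}, we get $d'\in\bbA'$ and
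\begin{equation}\label{eq:d}
d'\in J\ \text{ if }i\geq n,\qquad d'\text{ is primitive of degree }m-1\ \text{ if }i=n-1.
\end{equation}
For $h\in\SL_2(\bbA')$, the pair $(gh,A'h)$ lies in $\widetilde V_i$ whenever the top left entry of $A'h$ is primitive of degree $m$ and its off-diagonal entries lie in $J$.

On $\widetilde V_i$, put $u=[x_m/a_m]\in\bbA'$ and $x'=x-ua$. The reduction of $x'$ is divisible by $\pi'^{m+1}$. Let
\[
\widetilde P_i=\{(v,s)\in\widetilde V_i\times\bbA':a+sx'\text{ is invertible in }\bbB'/\xi\}.
\]

\begin{lemma}\label{lem:alldepth}
The sheaves $\widetilde V_i$ and $\widetilde P_i$ have depth $\geq c$. So do the preimages of $V^\circ(i,0)$ and $V^\circ(i,-1)$ in $\widetilde V_i$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:charts}, we may pull back to a chart on whose ambient affinoid $g$ is given. We combine Lemmas~\ref{lem:division} and~\ref{lem:chart}. For $z\in\bbB'$, they show that the locus where $z$ is invertible modulo $\xi$ is the increasing union of the charts $\{|z|_\xi>|\varpi|^N\}$. They also show that the locus where $z$ is small modulo $a$ is a chart, on which $z$ has a representative in $J$.

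Apply the first statement to $\delta$ or $a\delta$. Apply the second to $\xi^iy$ and $x$, and in the last case also to a lift of $\xi^{-1}x$. The representatives trivialize the torsor, and the product of a chart with $\bbA'\cong\Aff^\infty_C$ is a chart. For $\widetilde P_i$, apply the first statement once more, to $a+sx'$.
\end{proof}

\subsection{Shrinking supports}
The next proposition is the key step.

\begin{proposition}\label{prop:shrink}
For $i\geq n$, the map $H^c_c(V^\circ(i,-1))\to H^c_c(V^\circ(i,0))$ is surjective.
\end{proposition}

\begin{proof}
Write $\widetilde V=\widetilde V_i$. Let $V_{-1}\subset V_0\subset\widetilde V$ be the preimages of $V^\circ(i,-1)\subset V^\circ(i,0)$. By Lemmas~\ref{lem:alldepth} and~\ref{lem:depth}, pullback to these preimages is an isomorphism on $H^c_c$. We first check that
\begin{equation}\label{eq:smaller}
V_{-1}=\{|x'|_\xi<|a|_\xi\}.
\end{equation}
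If the inequality holds, then $x'-u_1a=\xi x''$ with $u_1,x''\in\bbA'$ and $\bar u_1=0$. So $x''\in J$, and $\xi^{-1}x$ is small. Conversely, suppose that $x'-u_1a=\xi x''$ with $u_1\in\bbB'$ and $x''\in J$. Then $u_1\in\bbA'$ by \eqref{eq:intersection}, and $\bar u_1$ is divisible by $\pi'$. So $|u_1|_\xi<1$.

Let $\bbD=\bbA'/\xi$ be the closed unit disc over the untilt, and put
\[
P=\widetilde P_i/\xi\bbA'=\{a+sx'\neq0\}\subset\widetilde V\times\bbD.
\]
The elements $a$ and $x'$ have no common zero modulo $\xi$, because $\det A$ is invertible there. By \eqref{eq:smaller}, the closed complement of $P$ therefore projects isomorphically onto $\widetilde V\setminus V_{-1}$, with inverse $s=-a/x'$. We get a map of excision triangles, with coefficients in $\Fp$:
\[
\begin{array}{ccccc}
R\Gamma_c(V_{-1})&\longrightarrow&R\Gamma_c(\widetilde V)&\longrightarrow&R\Gamma_c(\widetilde V\setminus V_{-1})\\[2pt]
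\downarrow&&\downarrow&&\|\\[2pt]
R\Gamma_c(P)&\longrightarrow&R\Gamma_c(\widetilde V\times\bbD)&\longrightarrow&R\Gamma_c(\widetilde V\setminus V_{-1}).
\end{array}
\]
The left arrow is pullback to $V_{-1}\times\bbD$ followed by extension by zero. The middle arrow is an isomorphism in degree $c$, since Lemma~\ref{lem:depth} identifies both groups with $H^c_c(\widetilde V\times\bbA')$. Hence $H^c_c(V_{-1})\to H^c_c(P)=H^c_c(\widetilde P_i)$ is surjective. Restricting to $s=0$, we conclude that a class on $V_0$ is carried by $V_{-1}$ as soon as it extends to $\widetilde P_i$.

It remains to extend classes. For $(v,s)\in\widetilde V\times\bbA'$, consider
\[
v\cdot\begin{pmatrix}1&-u\\0&1\end{pmatrix}\begin{pmatrix}1&0\\s&1\end{pmatrix}.
\]
Its top left entry $a+sx'$ is primitive of degree $m$. All its entries lie in $J$, by \eqref{eq:d} and $i\geq n$. So it lies in $\widetilde V$, and its image defines a map $\psi\colon\widetilde V\times\bbA'\to V(i,0)$.

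This map is quasi-compact. Indeed, let $Q\subset\widetilde V$ be quasi-compact. The pairs $(v,h)\in Q\times\SL_2(\bbA')$ with $vh\in\widetilde V$ are defined by the closed condition $|a(vh)_m|=1$. So the set of these $vh$ is quasi-compact.

Finally, $\psi^{-1}(V^\circ(i,0))=\widetilde P_i$, and at $s=0$ the map $\psi$ is the projection. Thus $\psi^*$ provides the required extension.
\end{proof}

\begin{proposition}\label{prop:last}
We have $H^c_c(V(n-1,0))=0$.
\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:alldepth} and~\ref{lem:depth}, we may work on $\widetilde V=\widetilde V_{n-1}$. By \eqref{eq:d}, the ratio $\sigma=y'_{m-1}/d'_{m-1}$ of Teichm\"uller coefficients is a function on $\widetilde V$. Let $\eta\in H^c_c(\widetilde V)$, and let $V_0$ be a relatively compact carrier. Choose $\varpi$ such that $|\varpi|$ bounds $y'_0,\dots,y'_{m-1}$ and $d'_0,\dots,d'_{m-2}$ on $V_0$. Then choose $s\in\mathfrak m$ with $|s|>|\varpi|$.

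The lower unipotent matrices with entry in $[s]\bbA'$ act on $\widetilde V$ from the right, since they do not change the reduction of $A'$. They fix $\eta$ by Lemma~\ref{lem:depth}. So $\eta$ is also carried by $V_1=V_0\smat{1}{0}{[s]}{1}$. This translation replaces $y'$ with $y'+[s]d'$, and on $V_0$ we have
\[
y'+[s]d'\equiv[s\,d'_{m-1}]\pi'^{m-1},\qquad\text{modulo }([\varpi],\pi'^m).
\]
Hence $|\sigma|\leq|\varpi|$ on $V_0$ and $|\sigma-s|\leq|\varpi|$ on $V_1$. Lemma~\ref{lem:move} with $f=\sigma/s$ gives $\eta=0$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:zastava}]
Proposition~\ref{prop:charts} handles the degrees below $c$. Let $\eta\in H^c_c(\calZ)$. It has a carrier inside a quasi-compact subsheaf $Q$, and we can cover $Q$ by one point $g\in\widehat{\calZ}(R)$.

Conjugation by $\operatorname{diag}([\varpi]^{-1},[\varpi])\in\calH(\bbB)$ is an automorphism of $\calZ$ that multiplies $y$ by $[\varpi]^2$. So we may assume that $y$ is small on $Q$. Next we choose $t$. Up to a unit, $a\delta=\pi'^e-[\varpi]b$ for some $e$, some $\varpi$ and some $b\in\bbA'$. This element is invertible modulo $\xi$ once $|t|^e>|\varpi|$. For such $t$ we have $Q\subset\calZ^\circ$. Finally, $\xi^jx$ is small on $Q$ for large $j$. So $\eta$ is carried by $V^\circ(n-1,j)$ for some $j\geq0$.

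For $j\geq1$, Lemma~\ref{lem:shift} identifies the inclusion $V^\circ(n-1,j-1)\subset V^\circ(n-1,j)$ with the inclusion $V^\circ(n-1+j,-1)\subset V^\circ(n-1+j,0)$. The latter is surjective on $H^c_c$ by Proposition~\ref{prop:shrink}. By descending induction on $j$, the class $\eta$ is carried by $V^\circ(n-1,0)\subset V(n-1,0)$. It vanishes by Proposition~\ref{prop:last}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We reduced to Iwahori Schubert varieties of a simply connected group in Section~\ref{sec:minimal}. Suppose that a bad pair exists. Propositions~\ref{prop:nonzero} and~\ref{prop:remove} give $\gamma=\lambda-\mu\neq0$ with $H^{\langle2\rho,\gamma\rangle}_c(\calZ^\gamma)\neq0$. This contradicts Theorem~\ref{thm:zastava}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
The first two claims follow from \cite[Theorem 1.1 and Lemma 2.21]{CL25}. So $\IC_\lambda*\IC_\mu$ is the shifted direct image of $\Fp$ along the birational convolution map $q$ onto $\sS_{\lambda+\mu}$. One Demazure variety resolves both the source and the target of $q$. Both resolutions are composites of maps whose fibers are points or projective lines \cite[Lemma 4.16]{CL25}. Hence $Rq_*\Fp=\Fp$.
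\end{proof}

\begin{remark}
Proposition~\ref{prop:shrink} uses that $\SL_2$ is reductive over $O'$. The translates of the divisor $a\equiv0$ under one root group fill exactly the complement of the locus \eqref{eq:smaller}, on which the opposite root group makes $x$ divisible by $\xi$. A multipliable simple root leads to a ramified $\mathrm{SU}_3$, which has no reductive model. We do not know a replacement for the proposition in that case.
\end{remark}

\end{document}
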